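\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\bar\alpha}
\newcommand{\Lp}{\Lambda_+}
\newcommand{\Lm}{\Lambda_-}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Optimal H\"older and Liouville exponents]{The optimal H\"older and Liouville exponents at large ellipticity ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Optimal regularity; measurable coefficients; Liouville-type theorems; monotonicity formulas; symmetrization.}

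\begin{abstract}
We find the exact value of the optimal H\"older exponent for divergence form equations with symmetric measurable coefficients, in every dimension $n\ge3$ and for every sufficiently large ellipticity ratio. It is the eigenvalue of an explicit Riccati equation, which in the plane gives the exponent of Piccinini and Spagnolo. The exponent is attained, and it equals the least growth at infinity of a non-constant entire solution. The proof rests on a sharp monotonicity formula built from the flux through the level sets of the solution.
\end{abstract}
\maketitle

\section{Introduction}
By the theorem of E. De Giorgi \cite{DG} and J. Nash \cite{N}, weak solutions of
\begin{equation}\label{pde}
\mathrm{div}(A\nabla u)=0
\end{equation}
in an open subset of $\R^n$ are H\"older continuous whenever $A$ belongs to the class $M(\lambda,L)$ of symmetric measurable matrices with
$$\lambda|\xi|^2\le A(x)\xi\cdot\xi\le L|\xi|^2 .$$
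Let $\alpha^*$ be the supremum of the exponents that are valid for all such solutions. J. Moser \cite{Mo} also proved that an entire solution with $|u|\le C(1+|x|^k)$ is constant if $k>0$ is small. Let $k^*$ be the supremum of these $k$. Both numbers depend only on $n$ and on
$$\Lambda:=\sqrt{L/\lambda}.$$

In the plane both are known. L. Piccinini and S. Spagnolo \cite{PS} showed that $\alpha^*=1/\Lambda$, the upper bound coming from an example of N.G. Meyers \cite{Me}. G. Tortone \cite{T} showed that $k^*=1/\Lambda$ as well. He also proved that $\alpha^*\ge k^*$ in every dimension, and raised the problem of computing and comparing the two exponents when $n\ge3$.

For $n\geq3$ the examples of \cite{Me,PS} give an upper bound of order $\Lambda^{-2}$, while the Harnack inequality of E. Bombieri and E. Giusti \cite{BG} gives the lower bound $e^{-C_n\Lambda}$. The polynomial behavior was long expected to be the true one (see \cite{Mos} and the discussion in \cite{G}). Recently A. Guerra \cite{G} disproved this by constructing homogeneous solutions of degree at most $e^{-c_n\Lambda}$. These results leave open even the constant in front of $\Lambda$. Here we compute the exponents themselves when $\Lambda$ is large.

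\subsection{Main results and organization of the paper.}
Set
$$m:=n-2,\qquad \Lambda_\pm:=\tfrac12(\Lambda\pm\Lambda^{-1}),\qquad \ab:=\alpha+m,$$
and consider, for $\alpha>0$, the Riccati-type problem
\begin{equation}\label{ric}
w'+m\cot\theta\; w=\Lp(\alpha\ab+w^2)+\Lm\sqrt{(\alpha^2+w^2)(\ab^2+w^2)},\qquad w(0)=0.
\end{equation}
There is exactly one value $\alpha=\alpha_n(\Lambda)$ for which $w$ blows up at $\theta=\pi/2$ (Lemma \ref{l:ric}). If $\Lambda=1$, then $w=\tan\theta$ and $\alpha=1$. If $n=2$, the equation reads $w'=\Lambda(\alpha^2+w^2)$ and $\alpha=1/\Lambda$.

\begin{theorem}\label{t:main}
For every $n\ge3$ there is $\Lambda_n$ such that, if $\Lambda\ge\Lambda_n$, then
$$\alpha^*=k^*=\alpha_n(\Lambda).$$
More precisely, let $\alpha=\alpha_n(\Lambda)$ and $A\in M(\lambda,L)$. Every solution of \eqref{pde} in $B_R$ satisfies
\begin{equation}\label{osc}
\osc_{B_r}u\le C(n,\Lambda)\Big(\frac rR\Big)^{\alpha}\osc_{B_R}u\qquad\text{for }0<r\le R.
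\end{equation}
In particular, solutions belong to $C^{0,\alpha}_{\rm loc}$, and entire solutions with $u=o(|x|^\alpha)$ at infinity are constant.
\end{theorem}

Sharpness is a consequence of the next result, which has no restriction on $\Lambda$.

\begin{proposition}\label{p:ex}
For every $n\ge3$ and $\Lambda>1$ there are a zero-homogeneous $A\in M(\lambda,L)$ and a non-zero entire solution of \eqref{pde} which is homogeneous of degree $\alpha_n(\Lambda)$.
\end{proposition}

Estimate \eqref{osc} follows from a monotonicity formula. Normalize $\lambda L=1$, and divide the surface measure $d\omega$ of $\Sp^{n-1}$ by $|\Sp^{n-2}|$. For a solution $u$ in $B_1$, $t=\log r$ and $s\in\R$, set
\begin{equation}\label{VF}
V(t,s):=\int_{\{u(r\omega)>s\}}d\omega,\qquad F(t,s):=r\int_{\{u(r\omega)>s\}}(A\nabla u)(r\omega)\cdot\omega\,d\omega .
\end{equation}

\begin{theorem}\label{t:mono}
Let $n\ge3$ and $\Lambda\ge\Lambda_n$. There are a constant $Q>0$ and a bounded Lipschitz function $Z(F,V)$, strictly increasing in $F\ge0$ and vanishing for $F=0$, which depend only on $n$ and $\Lambda$ and have the following property. For a solution $u$ in $B_1$, define $\Phi(r)$ by
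\begin{equation}\label{Phi}
\int_\R Z\Big(\frac{F(t,s)}{\Phi(r)},V(t,s)\Big)\,ds=Q\,\Phi(r),
\end{equation}
with $\Phi(r)=0$ if $F(t,\cdot)=0$. Then $r^{-\alpha_n(\Lambda)}\Phi(r)$ agrees almost everywhere with a non-decreasing function.
\end{theorem}

With the choice $Z=F$, the quantity $\Phi^2$ would be a multiple of the scaled Dirichlet energy used in \cite{PS,T}. Finally, the asymptotics of $\alpha^*$ can be read from \eqref{ric}.

\begin{corollary}\label{c:asy}
For every $n\ge3$ there is $c_n\in(0,\infty)$ such that
$$\alpha^*=k^*=(c_n+o(1))\,\Lambda^{n-2}e^{-(n-2)\pi\Lambda/4}\qquad\text{as }\Lambda\to\infty .$$
\end{corollary}

\begin{remark}
We expect Theorem \ref{t:main} to hold for all $\Lambda>1$, but we do not prove this. For $1<\Lambda<\Lambda_n$ we obtain only the upper bound of Proposition \ref{p:ex}. The threshold $\Lambda_n$ is not explicit, and it is needed only for Proposition \ref{p:1d} and the construction of $Z$.
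\end{remark}

The use of the spherical isoperimetric inequality on level sets goes back to \cite{FH,Ta} (see also \cite{Ba}). Lemma \ref{l:point} extends the pointwise inequality of \cite{PS,T}. The solution of Proposition \ref{p:ex} is an optimized form of the mechanism found in \cite{G}, where the coefficients couple the radial and tangential directions. The main difficulty is to show that coefficients which change from scale to scale cannot do better than this homogeneous example.

Section \ref{s:prel} contains the level set inequality and the definition of $\alpha_n(\Lambda)$. In Section \ref{s:hom} we prove Proposition \ref{p:ex} and study the homogeneous solution for large $\Lambda$. In Section \ref{s:1d} we construct $Z$ and prove a sharp one-dimensional inequality. Section \ref{s:gen} deduces Theorems \ref{t:mono} and \ref{t:main} and Corollary \ref{c:asy}.

\section{Preliminary results}\label{s:prel}
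From now on $n\ge3$, and the eigenvalues of $A$ lie in $[\Lambda^{-1},\Lambda]$. Note that $\Lp^2-\Lm^2=1$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$, and $a\asymp b$ means $ca\le b\le Ca$.

\subsection{Level sets on spheres.}
Let $P(\theta):=\sin^m\theta$. A cap of radius $\theta$ has perimeter $P(\theta)$ and measure $V=\int_0^\theta P\in[0,V_{\max}]$. We use $\theta$ and $V$ interchangeably as variables. Since $dP/dV=m\cot\theta$, the function $P$ is concave in $V$. By the isoperimetric inequality, every set of measure $V$ has perimeter at least $P$.

We split vectors as $E=E_re_r+E_\Sp$ into radial and tangential parts, and define
$$\cE(J,p,b,\tau):=\frac{(J+(1+\tau)b)^2+p^2}{\mu}-\mu b^2,\qquad \mu=\mu(\tau):=\Lp+\sqrt{\Lm^2+\tau^2}.$$

\begin{lemma}\label{l:point}
If $J=AE$, then $J\cdot E+2bE_r\ge\cE(J_r,|E_\Sp|,b,\tau)$ for all $b,\tau\in\R$.
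\end{lemma}
\begin{proof}
We have $\mu\ge\Lambda$ and $\mu^2-2\Lp\mu+1=\tau^2$. Hence $(\mu-a)(\mu-a^{-1})\ge\tau^2$ for every eigenvalue $a$ of $A$, and so
$$A\xi\cdot\xi+A^{-1}\xi'\cdot\xi'\le\mu(|\xi|^2+|\xi'|^2)+2\tau\,\xi\cdot\xi'\qquad\text{for all }\xi,\xi'.$$
Expanding $|A^{1/2}(E-\xi)-A^{-1/2}\xi'|^2\ge0$, we get
$$J\cdot E\ge2J\cdot\xi+2E\cdot\xi'-\mu(|\xi|^2+|\xi'|^2)-2(1+\tau)\,\xi\cdot\xi'.$$
Take $\xi=\mu^{-1}(J_r+(1+\tau)b)e_r$ and $\xi'=\mu^{-1}E_\Sp-be_r$.
\end{proof}

Let $u$ be a solution in $B_1$, and let $\varphi_\epsilon$ be an even mollifier on $\R$, positive exactly on $(-\epsilon,\epsilon)$. Denote by $V^\epsilon,F^\epsilon,\Pi^\epsilon$ the convolutions of $V,F,P(V)$ with $\varphi_\epsilon(t)\varphi_\epsilon(s)$. By concavity, $\Pi^\epsilon\le P(V^\epsilon)$.

\begin{lemma}\label{l:level}
The function $e^{mt}F^\epsilon$ is nonnegative and non-decreasing in $t$. For fixed $t$, the set $I^\epsilon_t:=\{s:0<V^\epsilon<V_{\max}\}$ is a bounded interval on which $V^\epsilon_s<0$, and $F^\epsilon=0$ outside it. As a function of $V^\epsilon$, the function $F^\epsilon(t,\cdot)$ belongs to $H^1_0(0,V_{\max})$. On $I_t^\epsilon$, for all $b,\tau\in\R$,
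\begin{equation}\label{level}
F^\epsilon_t+mF^\epsilon+2bV^\epsilon_t\ge|V^\epsilon_s|\;\cE\Big(\frac{F^\epsilon_s}{V^\epsilon_s},\frac{\Pi^\epsilon}{|V^\epsilon_s|},b,\tau\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $E:=r\nabla u$, $J:=AE$ and $\psi(s):=\int_{-\infty}^s\varphi_\epsilon$. Testing \eqref{pde} with $\psi(u-s)$ times a radial cut-off gives, for almost every $r$,
\begin{equation}\label{flux}
r^m\int_{\Sp^{n-1}}\psi(u-s)J_r\,d\omega=\frac1{|\Sp^{n-2}|}\int_{B_r}\varphi_\epsilon(u-s)\,A\nabla u\cdot\nabla u\,dx .
\end{equation}
This proves the first claim. It also shows that $F^\epsilon=0$ where $V^\epsilon=V_{\max}$.

Consider the measure $d\mathfrak m:=\varphi_\epsilon(t-t')\varphi_\epsilon(u-s)\,d\omega\,dt'$. Then
$$-V^\epsilon_s=\int d\mathfrak m,\quad V^\epsilon_t=\int E_r\,d\mathfrak m,\quad -F^\epsilon_s=\int J_r\,d\mathfrak m,\quad F^\epsilon_t+mF^\epsilon=\int J\cdot E\,d\mathfrak m .$$
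The coarea formula and the isoperimetric inequality give $\int|E_\Sp|\,d\mathfrak m\ge\Pi^\epsilon$. Since $u$ is continuous and the annulus is connected, $\mathfrak m\ne0$ for $s\in I^\epsilon_t$. Now \eqref{level} follows from Lemma \ref{l:point} and Jensen's inequality, because $\cE$ is convex in $(J,p)$ and increasing in $p\ge0$. Finally, $\int(F^\epsilon_s)^2|V^\epsilon_s|^{-1}ds\le\iint J_r^2\,d\mathfrak m\,ds<\infty$.
\end{proof}

\subsection{The Riccati equation.}
We denote the right-hand side of \eqref{ric} by $H(w)$.

\begin{lemma}\label{l:ric}
Problem \eqref{ric} has a unique solution, and $w'>0$. There is a unique $\alpha=\alpha_n(\Lambda)>0$ for which $w$ blows up at $\pi/2$. It satisfies $\Lp^2\alpha\ab\le m+1$.
\end{lemma}
\begin{proof}
Near the origin, the equation $w=P^{-1}\int_0^\theta PH(w)$ is solved by contraction, and $w'(0)=H(0)/(m+1)>0$. At a first zero of $w'$ we would have $w''=mw/\sin^2\theta>0$, which is impossible.

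The solution is continuous and strictly increasing in $\alpha$. The function $\arctan w$ solves a regular equation and reaches the value $\pi/2$ transversally. Hence the blow-up point is continuous and strictly decreasing in $\alpha$. For small $\alpha$ the solution stays small on $[0,\pi/2]$. If $\Lp^2\alpha\ab\ge m+1$, then $\Lp w\ge\tan\theta$ by comparison, so blow-up occurs no later than $\pi/2$.
\end{proof}

\section{The homogeneous solution}\label{s:hom}
From now on $\alpha=\alpha_n(\Lambda)$ and $w$ is the corresponding solution. The function $1/w$ solves a regular equation near $\pi/2$, and it extends to a smooth function on $(0,\pi)$ which is odd about $\pi/2$. Set
\begin{gather*}
\gamma:=\sqrt{\frac{\alpha^2+w^2}{\ab^2+w^2}},\qquad k_1:=\Lp+\Lm\gamma,\qquad k_2:=\Lp+\frac{\Lm}\gamma,\\
j:=\ab k_1-m\Lp=\Lp\alpha+\Lm\ab\gamma,\qquad j_*:=\alpha k_2+m\Lp .
\end{gather*}
These functions are smooth and even about $\pi/2$, and $\gamma$ increases on $(0,\pi/2)$ from $\alpha/\ab$ to $1$. Direct computation gives
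\begin{equation}\label{alg}
k_1k_2=\Lp(k_1+k_2)-1,\qquad k_1j_*=k_2j+m,\qquad H=\ab j+k_1w^2=\alpha j_*+k_2w^2 .
\end{equation}
Define even functions $f,G$ and odd functions $g,v$ by
$$\frac{f'}f=h:=\frac{\ab j}w,\quad f(\tfrac\pi2)=\tfrac12,\qquad \frac{G'}G=\frac{\alpha j_*}w,\quad G(\tfrac\pi2)=1,\qquad g:=\frac{\ab f}{Pw},\quad v:=\frac{\alpha G}{Pw}.$$
By \eqref{ric} and \eqref{alg},
\begin{equation}\label{sys}
g'=-k_1wg,\qquad v'=-k_2wv,\qquad f'=Pjg,\qquad G'=Pj_*v .
\end{equation}
Thus $g$ and $v$ have positive limits at $\theta=0$, while $f$ and $G$ vanish there to order $m+1$.

\begin{proof}[Proof of Proposition \ref{p:ex}]
Let $\theta$ be the angle from a fixed axis and $u:=r^\alpha g(\theta)$. Then $E=r\nabla u=r^\alpha g\,(\alpha e_r-k_1we_\theta)$. Set $J:=r^\alpha g\,(je_r-we_\theta)$.

Since $(Pwg)'=\ab f'=\ab Pjg$, the field $J/r$ is divergence free off the axis. It is $O(r^{\alpha-1})$, so it is weakly divergence free in $\R^n$. Moreover,
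$$J-\Lp E=\Lm r^\alpha g\,\big(\ab\gamma\,e_r+(\Lm+\Lp\gamma)w\,e_\theta\big).$$
This vector has length $\Lm|E|$, because $\ab^2\gamma^2-\alpha^2=(1-\gamma^2)w^2$. Hence there is a symmetric orthogonal matrix $O(\omega)$ with $J-\Lp E=\Lm OE$. The matrix $A:=\Lp\mathrm{Id}+\Lm O$ has eigenvalues $\Lambda^{\pm1}$ and satisfies $AE=J$.
\end{proof}

On this solution Lemma \ref{l:point} is an equality for suitable $b$ and $\tau$.

\begin{lemma}\label{l:eq}
Let $\tau_0:=(k_2-k_1)/(k_1+k_2)$ and $b_0:=mg/(2k_2)$. At the point $(J,p,b,\tau)=(jg,-g',b_0,\tau_0)$ we have
\begin{gather*}
\cE=\alpha gJ+wgp+2\alpha gb,\qquad \cE_b=2\alpha g,\qquad \cE_\tau=0,\\
\cE_J=g\Big(\alpha+\ab\frac{k_1}{k_2}\Big),\qquad \cE_p=wg\Big(1+\frac{k_1}{k_2}\Big).
\end{gather*}
\end{lemma}
\begin{proof}
By the first identity in \eqref{alg},
$$\mu(\tau_0)=\frac{2k_1k_2}{k_1+k_2},\qquad jg+(1+\tau_0)b_0=\frac{\mu g}2\Big(\alpha+\ab\frac{k_1}{k_2}\Big).$$
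This gives $\cE_J$, $\cE_p$ and $\cE_b$. Since $2\cE=J\cE_J+p\cE_p+b\cE_b$, the formula for $\cE$ amounts to
$$(\ab k_1-\alpha k_2)j-\alpha m=k_1(k_2-k_1)w^2,$$
which follows from the other two identities in \eqref{alg}. So equality holds in Lemma \ref{l:point} for the solution above. As that lemma holds for every $\tau$, we get $\cE_\tau=0$.
\end{proof}

To describe the limit $\Lambda\to\infty$ we use the variable
$$x:=\Lambda\ab\int_{\pi/2}^\theta\frac{d\theta}P\in\R .$$
A prime on a function of $\theta$ denotes $d/d\theta$, and a subscript $x$ denotes $d/dx$. By Lemma \ref{l:ric}, $\alpha\le C\Lambda^{-2}$.

\begin{lemma}\label{l:layer}
As $\Lambda\to\infty$, in $C^\infty_{\rm loc}$ with respect to $x$,
$$f\to f_\infty,\qquad \gamma\to\frac{f_\infty}{1-f_\infty},\qquad g^2\to1-2f_\infty,\qquad G\to1 .$$
Here $f_\infty>0$ is even, has a non-degenerate maximum $1/2$ at the origin, and solves
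\begin{equation}\label{finf}
|f_x|=\frac{f\sqrt{1-2f}}{2(1-f)} .
\end{equation}
\end{lemma}
\begin{proof}
The function $z:=\ab/w$ vanishes at $x=0$, and its equation converges smoothly to $z_x=-\frac12(1+\sqrt{1+z^2})$. In the limit we have
$$\gamma=(1+z^2)^{-1/2},\qquad(\log f)_x=\tfrac12\gamma z,\qquad(\log\gamma)_x=\tfrac12\gamma z(1+\gamma),$$
together with $(\log G)_x=0$ and $g=fz$. Hence $f=\gamma/(1+\gamma)$, and the rest follows.
\end{proof}

Away from the equator we need uniform estimates. Set
$$\gamma_*:=\frac{\alpha}{\ab\gamma}\in(0,1],\qquad d:=\frac1{h\sin\theta},\qquad \eps:=\gamma+\gamma_*+d,\qquad D:=\frac1h\frac{d}{d\theta}.$$
Thus $D$ is the derivative with respect to $\log f$. Note that
\begin{equation}\label{jj}
j=\ab\gamma(\Lm+\Lp\gamma_*),\qquad j_*=\ab(\Lp+\Lm\gamma_*).
\end{equation}

\begin{lemma}\label{l:prof}
For large $\Lambda$, the following hold in the region $\{\theta<\pi/2,\ \gamma\le1/2\}$.
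\begin{itemize}
\item[(a)] $c\Lambda\le h\le C(\Lambda+\theta^{-1})$ and $\gamma_*+d\le C\min\{1,(\Lambda\theta)^{-1}\}$.
\item[(b)] For $1\le i\le3$, we have $|D^i\gamma|+|D^i\gamma_*|+|D^i\log h|\le C\eps$ and $|D^i\log\gamma|+|D^i\log G|\le C$. Moreover $|D\eps|\le C\eps$.
\item[(c)] $D\log(\gamma G)\ge c$ and $g\le C$.
\end{itemize}
\end{lemma}
\begin{proof}
In this region $w\le C$, $\gamma\asymp\alpha+w$ and $h\asymp\Lambda(1+\alpha/w)$. The integral form of \eqref{ric} gives $w\ge c\Lambda\alpha\theta$. Since $w'>0$, we also have $m\cot\theta\le H/w=h+k_1w\le Ch$. These facts imply (a).

Let $\hat c:=m\cot\theta/h\le md$. Using $w^2=\ab^2\gamma^2(1-\gamma_*^2)/(1-\gamma^2)$ and \eqref{jj}, we find
\begin{gather*}
D\log w=1-\hat c+\frac{\gamma(1-\gamma_*^2)(\Lp+\Lm\gamma)}{(1-\gamma^2)(\Lm+\Lp\gamma_*)},\\
D\log\gamma=-D\log\gamma_*=\frac{(1-\gamma^2)(1-\gamma_*^2)}{1-\gamma^2\gamma_*^2}\,D\log w,\\
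D\log h=\frac{\Lm}{\Lm+\Lp\gamma_*}D\log\gamma-D\log w,\qquad D\log G=\gamma_*\frac{\Lp+\Lm\gamma_*}{\Lm+\Lp\gamma_*},\\
D\hat c=-md^2-\hat c\,D\log h,\qquad Dd=-d\Big(\frac{\hat c}m+D\log h\Big).
\end{gather*}
This is a closed system for the bounded quantities $(\gamma,\gamma_*,\hat c,d)$, and its right-hand sides are smooth uniformly in $\Lambda$. The expressions for $D\gamma,D\gamma_*,D\hat c,Dd$ and $D\log h$ vanish when the four quantities do. This proves (b).

Fix $T=T(n)$ so large that $\hat c,\gamma_*\le1/2$ for $\Lambda\theta\ge T$. In that range $D\log\gamma\ge c$ and $w'\ge c\Lambda w$. For $\Lambda\theta\le T$, the inequality $w'\le C\Lambda(\alpha+w)$ gives $w\le C\alpha$. Hence $\gamma_*\ge c$ and $D\log G\ge c$ there. Since $\gamma$ and $G$ are increasing, $D\log(\gamma G)\ge c$ everywhere. The same two cases show that $\int k_1w\,d\theta\le C$ over the region. So $g\le C$, by \eqref{sys} and Lemma \ref{l:layer}.
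\end{proof}

\section{The one-dimensional inequality}\label{s:1d}
Throughout this section $\Lambda$ is large, depending on $n$ and on constants which are fixed in terms of $n$.

\subsection{The function $Z$.}
Define $Z_0$ on $[0,1/2]$ by $Z_0(f)=G$, and let $\rho_0:=(\ab/\alpha)Z_0'$. By \eqref{sys} and \eqref{jj},
\begin{equation}\label{rho0}
f\rho_0(f)=\frac{j_*}jG=\frac{G}{\gamma}\,\frac{\Lp+\Lm\gamma_*}{\Lm+\Lp\gamma_*}.
\end{equation}
By \eqref{sys}, $Z_0'$ has a positive limit at $0$. An even smooth function of $x$ is a smooth function of $x^2$, with its $C^k$ norm controlled by the original $C^{2k}$ norm \cite{W}. So Lemma \ref{l:layer} shows that $F^2\rho_0(F)$ is smooth up to $F=1/2$ and converges to $1-F$ in $C^\infty_{\rm loc}((0,1/2])$.

Fix a smooth function $\zeta$ on $[0,\infty)$ such that
$$\zeta=1-F\ \text{ on }[0,\tfrac12],\qquad -1\le\zeta'\le0,\qquad \zeta\ \text{ is constant on }[\tfrac35,\infty).$$
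Using a Taylor polynomial at $1/2$ and a cut-off, we extend $Z_0$ to $[0,\infty)$ so that $F^2\rho_0\to\zeta$ in $C^4_{\rm loc}((0,\infty))$ and $F^2\rho_0=\zeta$ for $F\ge1$. Then $Z_0$ is bounded and increasing, and $Z_0\to1$ uniformly on $[\delta,\infty)$ for each $\delta>0$.

Next we modify $Z_0$ near the curve $F=f(\theta)$. Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For a large constant $N$, set
$$y:=\log\frac F{f(\theta)},\qquad \eta(y):=y\chi(y/N),\qquad \sigma(\theta):=\frac m{k_1j_*},$$
and define
\begin{equation}\label{Z}
Z(F,\theta):=Z_0\big(Fe^{-\sigma\eta(y)}\big),\qquad \tau:=\tau_0\,\chi(y/N),\qquad b:=\frac{Z_V}{2Z_F}=\frac{Z_\theta}{2PZ_F}.
\end{equation}
Outside the \emph{tube} $\{|y|<N\}$ we have $Z=Z_0$ and $b=\tau=0$. The functions $\Lambda^2\sigma$ and $\tau_0$ depend smoothly on $(\gamma,\gamma_*)\in[0,1]^2$, uniformly in $\Lambda$. In particular $Z_F>0$. Since $fh=f'=O(P)$ near the poles, $Z$ is Lipschitz in $(F,V)$. By \eqref{alg} and \eqref{sys}, on the curve $F=f(\theta)$ we have
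\begin{equation}\label{onf}
Z=G,\qquad Z_F=(1-\sigma)\frac{G'}{f'}=\frac{k_2v}{k_1g},\qquad b=b_0,\qquad \tau=\tau_0 .
\end{equation}

For $\ell\ge0$ let
$$\cK_\ell(\theta,F,F',p):=PZ_F\,\cE(F'/P,p,b,\tau)-(\ab FZ_F+\alpha\ell Z)\,p,$$
and define $\cL_\ell(x,F,F_x)$ by $\alpha\cL_\ell\,dx=(\min_p\cK_\ell)\,d\theta$. Explicitly, with $\rho:=(\ab/\alpha)Z_F$, $a:=\mu(\tau)/\Lambda$ and $\beta:=Z_x/(2Z_F)$,
\begin{equation}\label{L}
\cL_\ell=\frac\rho{aP^2}\big(F_x+(1+\tau)\beta\big)^2-U_\ell,\qquad
U_\ell:=a\rho\Big[\frac{\Lambda^2\beta^2}{P^2}+\frac14\Big(F+\frac{\ell Z}\rho\Big)^2\Big].
\end{equation}
This Lagrangian is invariant under $x\mapsto-x$. Finally, let $Q:=\int_0^\pi G|g'|\,d\theta$. The goal of the section is the following inequality.

\begin{proposition}\label{p:1d}
For a suitable $N=N(n)$ and all large $\Lambda$, there is $\ell_*=\ell_*(n,\Lambda)$ with the following property. If $F\in H^1_0(0,V_{\max})$ is nonnegative and $F\not\equiv0$, then
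\begin{equation}\label{1d}
\int_\R\cL_\ell[F]\,dx+(\ell-1)Q\ge0\qquad\text{for some }\ell\in[0,\ell_*].
\end{equation}
\end{proposition}

The integral is finite, since $F\le C_F\sqrt V$ near $V=0$, and similarly at the other end. We first check that $f$ is a critical point.

\begin{lemma}\label{l:EL}
The function $f$ solves the Euler--Lagrange equation of $\cL_1$. Along it, $\cL_1=(gG)_x$ and $\partial_\ell\cL_\ell|_{\ell=1}=-G|g_x|$. In particular $\int_\R\cL_1[f]\,dx=0$.
\end{lemma}
\begin{proof}
Evaluate at $F=f$ and $p=-g'$, using Lemma \ref{l:eq} and \eqref{onf}. First, $\partial_p\cK_1=Pwv-\alpha G=0$, so this $p$ is the minimizer. Next,
$$P\cE=\alpha gf'+\ab fp+2\alpha gPb,$$
which gives $\cK_1=\alpha gG'-\alpha Gp=\alpha(gG)'$. Since $2PZ_Fb_F=Z_{F\theta}-2PbZ_{FF}$ and $\cE_\tau=0$, we also get
$$\partial_{F'}\cK_1=\alpha gZ_F+\ab v,\qquad \partial_F\cK_1=\alpha g\,(Z_{FF}f'+Z_{F\theta})-(\alpha+\ab)Z_Fp .$$
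The second expression is the derivative of the first, because $g'=-p$ and $v'=-Z_Fp$.
\end{proof}

\subsection{Small values of $F$.}
For $0<F<1/2$, let $x_F<0$ be the point where $f=F$. We write $\theta_F,\gamma_F,h_F$ for the values at that point. Let
$$\cH_\ell:=F_x\,\partial_{F_x}\cL_\ell-\cL_\ell$$
be the Hamiltonian, and let $\nu(F)$ be the value of $\cH_1$ along $f$ at $x_F$. Along $f$ we have $\beta=O(\Lambda^{-2})f_x$ and $f_x=PF\hat h$, where $\hat h:=h_F/(\Lambda\ab)$. For small $\gamma_F$ we have $\hat h\ge0.45$, and \eqref{L} and \eqref{rho0} give
\begin{equation}\label{nu}
\nu(F)=F^2\rho_0(F)\big(\hat h^2+\tfrac14+O(\gamma_F)\big)\big(1+O(\Lambda^{-2})\big).
\end{equation}
Since $f\hat h/P=gj/(\Lambda\ab)\asymp g\gamma$, it follows that, along $f$,
\begin{equation}\label{nudx}
\nu\,dx\asymp Gg\,d\log f\le CG\,d\log f .
\end{equation}
For $\tilde\nu>U_\ell$, define
$$W(F,x;\ell,\tilde\nu):=\min_{F_x>0}\frac{\cL_\ell(x,F,F_x)+\tilde\nu}{F_x}.$$
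At $(x,\ell,\tilde\nu)=(x_F,1,\nu(F))$ the minimum is attained at $F_x=f_x$. Denote its value by $W_1(F)$. By Lemma \ref{l:EL} and the identity $(\cH_1)_x=-\partial_x\cL_1$ along $f$, at this point we have
\begin{equation}\label{W1}
W_1f_x=\cL_1[f]+\nu\asymp\nu,\qquad W_x=-\nu'(F),\qquad W_{\tilde\nu}=\frac1{f_x},\qquad W_\ell=-\frac{G|g_x|}{f_x}.
\end{equation}

The next lemma is the key point: the strict convexity of $1/P$ in $x$ survives the modification \eqref{Z}.

\begin{lemma}\label{l:conv}
There are $N$, $\epsilon_0$ and $\delta_0$, depending only on $n$, such that the following holds for large $\Lambda$. Let $0<F\le\delta_0$, $|\ell-1|\gamma_F\le\epsilon_0$ and $|\tilde\nu/\nu(F)-1|\le\epsilon_0$. Then, for every $x\in\R$,
\begin{equation}\label{conv}
U_\ell(F,x)\le\tfrac23\nu(F),\qquad W_{xx}\ge c\,\frac{P^2}{\Lambda^2\sin^2\theta}\,W>0 .
\end{equation}
Moreover, $\nu$ is increasing on $(0,\delta_0]$. Let $R_F:=\Lambda\theta_F/P(\theta_F)$. At $x_F$, the functions $W$ and $R_FW_x$ are bounded by $CW_1$, and so are their derivatives up to order two with respect to $\ell\gamma_F$ and $\tilde\nu/\nu(F)$.
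\end{lemma}
\begin{proof}
We choose $N$ first and then $\delta_0\ll e^{-N}$. For $F\le\delta_0$, the tube then consists of a part where Lemma \ref{l:prof} applies and $\gamma\le2e^N\delta_0$, and of its mirror image. The two parts differ only by the sign of $\beta$, so we consider the first.

Fix $F$. Call a function $\phi$ of $\theta$ \emph{small} if, in the tube,
$$|\phi|+|D\phi|\le C_N\Lambda^{-2},\qquad |D^2\phi|\le\Big(\frac CN+C_N\eps\Big)\Lambda^{-2},$$
where $C$ is independent of $N$. A uniformly $C^2$ function of finitely many small quantities, vanishing at the origin, is again small when $\Lambda$ is large. By \eqref{Z},
$$\beta=PF\hat h\,\hat\beta,\qquad \hat\beta:=\frac h{2h_F}\,\frac{\sigma\eta'-\eta\,D\sigma}{1-\sigma\eta'} .$$
We have $Dy=-1$, $|\eta'|\le C$ and $|\eta''|+|\eta'''|\le C/N$. By Lemma \ref{l:prof}(b), $|h/h_F-1|\le C_N\eps$ in the tube, and the derivatives of $\Lambda^2\sigma$, $\tau_0$ and $\log h$ are $O(\eps)$. Therefore
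$$\sigma\eta,\qquad\sigma\eta',\qquad a-1,\qquad(1+\tau)\hat\beta,\qquad\Lambda^2\hat\beta^2$$
are small. By \eqref{rho0} and Lemma \ref{l:prof}(b), the functions $\log Z_0$ and $\log\rho_0$ have bounded first and second derivatives with respect to $\log F$. So $Z/Z_0(F)-1$ and $\rho/\rho_0(F)-1$ are small as well.

Since $Z_0/(F\rho_0)\le C\gamma_F$, the first inequality in \eqref{conv} now follows from \eqref{nu}, if $\epsilon_0$ and $\delta_0$ are small. Computing the minimum, we have
$$W=\frac{2\rho(1+\tau)\beta}{aP^2}+\frac2P\sqrt{\frac\rho a}\;\sqrt{\frac{\rho(1+\tau)^2\beta^2}{aP^2}+\tilde\nu-U_\ell}\,.$$
Thus $PW/\sqrt{\rho_0\nu}$ is a uniformly smooth function of the small quantities above and of the bounded parameters
$$F\hat h\sqrt{\rho_0/\nu},\qquad F^2\rho_0/\nu,\qquad \ell Z_0/(F\rho_0),\qquad\tilde\nu/\nu .$$
Consequently
$$W=\frac{1+e}P\,W_0,\qquad W_0:=2\sqrt{\rho_0\Big(\tilde\nu-\frac{\rho_0}4\Big(F+\frac{\ell Z_0}{\rho_0}\Big)^2\Big)}\asymp\sqrt{\rho_0\nu}.$$
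Here $W_0$ is independent of $x$. The function $e$ vanishes outside the tube and is small, and so are its derivatives with respect to $\ell\gamma_F$ and $\tilde\nu/\nu$.

We have $e'=hDe$ and $e''=h^2(D^2e+De\,D\log h)$. By Lemma \ref{l:prof}(a), $\theta|e'|\le C_N/\Lambda$ and
$$\theta^2|e''|\le C\Big(\theta+\frac1\Lambda\Big)^2\Big(\frac1N+C_N\eps\Big)\le\frac CN+C_N\delta_0+\frac{C_N}\Lambda .$$
On the other hand,
$$W_{xx}=\frac{PW_0}{(\Lambda\ab)^2}\Big(\frac{m(1+e)}{\sin^2\theta}+e''-m\cot\theta\;e'\Big).$$
Taking $N$ large, then $\delta_0$ small, then $\Lambda$ large, we obtain \eqref{conv}. The bounds on $W$ and $R_FW_x$ follow from the same representation.

Finally, $e=0$ near $x=0$, so $W_x=0$ at $x=0$. By convexity and \eqref{W1}, $\nu'(F)=-W_x(x_F)>0$.
\end{proof}

\begin{lemma}\label{l:out}
After reducing $\epsilon_0$, there are $c_0,C_0>0$, depending only on $n$, with the following property. Let $0<F_1\le\delta_0$, let $x_1,\gamma_1,\nu_1$ be the values of $x_F,\gamma_F,\nu$ at $F_1$, and let $Q_1:=\int_{-\infty}^{x_1}G|g_x|\,dx$. Let $F$ be as in Proposition \ref{p:1d}, with $F\le F_1$ on $(-\infty,x_1+\xi]$ and $F(x_1+\xi)=F_1$. If $|\ell-1|\gamma_1\le\epsilon_0$, then
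\begin{equation}\label{out}
\int_{-\infty}^{x_1+\xi}\cL_\ell[F]\,dx\ge\int_{-\infty}^{x_1}\cL_1[f]\,dx-(\ell-1)Q_1-\nu_1\xi-C_0\gamma_1^2(\ell-1)^2 .
\end{equation}
If $F_1$ is fixed and $\Lambda$ is large, the term $c_0\Lambda^{-1}\min\{\xi^2,\Lambda^2\}$ can be added to the right-hand side.
\end{lemma}
\begin{proof}
Fix a smooth function $\phi:\R\to[0,1]$ with $\phi=0$ on $(-\infty,\pi/6]$ and $\phi=1$ on $[\pi/3,\infty)$. For $|\kappa|\le\epsilon_0$, set
$$\tilde\nu(F):=(1+\kappa\phi(\theta_F))\nu(F),\qquad i(F):=\inf_{x\in\R}\big\{W(F,x;\ell,\tilde\nu(F))+\tilde\nu'(F)\,x\big\}.$$
Let $\bar F(x):=\max_{x'\le x}F(x')$. Almost everywhere on $\{\bar F_x>0\}$ we have $F=\bar F$ and $F_x=\bar F_x$. Elsewhere $\cL_\ell\ge-U_\ell\ge-\tilde\nu(\bar F)$, by \eqref{conv} and the monotonicity of $\nu$. Hence
$$\cL_\ell[F]\ge W(\bar F,x)\bar F_x-\tilde\nu(\bar F)\ge i(\bar F)\bar F_x-\big(\tilde\nu(\bar F)\,x\big)_x$$
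where $\bar F>0$, while $\cL_\ell[F]=0$ where $\bar F=0$. By \eqref{nu}, $\nu(F)\le C_\Lambda F^{2m/(m+1)}$ for small $F$. Since $\bar F=O(\sqrt V)$, we get $\tilde\nu(\bar F)x=O(Px)\to0$ as $x\to-\infty$. Therefore
\begin{equation}\label{out1}
\int_{-\infty}^{x_1+\xi}\cL_\ell[F]\,dx\ge\int_0^{F_1}i(F)\,dF-\tilde\nu(F_1)(x_1+\xi).
\end{equation}

To estimate $i(F)$, let $\varsigma:=|\ell-1|\gamma_F+|\kappa|1_{\{\theta_F\ge\pi/6\}}$. By \eqref{W1} and Lemma \ref{l:conv},
$$|W_x(x_F)+\tilde\nu'|\le C\varsigma\,W_1/R_F .$$
Moreover, $W$ is convex on $\R$, and $W_{xx}\ge cW_1/R_F^2$ for $|x-x_F|\le cR_F$. So, if $\epsilon_0$ is small, the infimum defining $i(F)$ differs from the value at $x_F$ by at most $C\varsigma^2W_1$. Expanding that value in $(\ell,\tilde\nu)$ by means of \eqref{W1}, we get along $F=f(x)$
$$i(f)f_x\ge\cL_1[f]+\big(\tilde\nu(f)\,x\big)_x-(\ell-1)G|g_x|-C\varsigma^2\nu .$$
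By \eqref{nudx}, Lemma \ref{l:prof} and $G\le1$,
$$\int_{-\infty}^{x_1}\gamma^2\nu\,dx\le C\gamma_1\int\gamma G\,d\log f\le C\gamma_1^2,\qquad\int_{\{\theta\ge\pi/6,\ x\le x_1\}}\nu\,dx\le C\Lambda .$$
Inserting this in \eqref{out1}, we obtain \eqref{out} with the additional terms
$$-\kappa\phi(\theta_{F_1})\nu_1\xi-C\Lambda\kappa^2 .$$
The choice $\kappa=0$ gives the first claim. If $F_1$ is fixed and $\Lambda\to\infty$, then $\phi(\theta_{F_1})=1$, and $\nu_1\to1/2$ by Lemma \ref{l:layer}. The choice $\kappa=-c\,\mathrm{sgn}(\xi)\min\{|\xi|/\Lambda,1\}$ gives the second claim.
\end{proof}

\subsection{The limit problem.}
As $\Lambda\to\infty$, the function $\cL_\ell+\frac12$ converges to
\begin{equation}\label{Linf}
\frac{\zeta(F)}{F^2}F_x^2+\frac{\Delta_\ell(F)}{4\zeta(F)},\qquad \Delta_\ell:=2\zeta-(\zeta+\ell F)^2 .
\end{equation}

\begin{lemma}\label{l:q}
For $\ell>0$, the function $\Delta_\ell$ has a simple first zero $M(\ell)$. The map $M$ is a decreasing bijection of $(0,\infty)$, and $M(1)=1/2$. The function
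$$q(\ell):=\int_0^{M(\ell)}\frac{\zeta+\ell F}{\sqrt{\Delta_\ell}}\,dF$$
is smooth, $q(1)=1$, and $(1-q(\ell))/(\ell-1)$ has a positive lower bound on every bounded interval $(0,\ell_0]$.
\end{lemma}
\begin{proof}
We have $\Delta_\ell(0)=1$ and
$$-\tfrac12\Delta_\ell'=\ell(\zeta+\ell F)-\zeta'(1-\zeta-\ell F).$$
For $F\le1/2$ this equals $\ell+(\ell-1)^2F>0$. For $F\ge1/2$ it is positive as long as $\Delta_\ell\ge0$, because then $\zeta+\ell F\le\sqrt{2\zeta}\le1$. Also $\partial_\ell\Delta_\ell<0$, $\Delta_0\ge c$, and $\Delta_1=1-2F$ on $[0,1/2]$. This gives the claims on $M$ and the smoothness of $q$.

Subtracting the identity $1=-\frac12\int_0^{M(\ell)}\Delta_\ell'/\sqrt{\Delta_\ell}$, we find
$$q(\ell)-1=\int_0^{M(\ell)}\frac{(1-\ell)(\zeta+\ell F)+\zeta'(1-\zeta-\ell F)}{\sqrt{\Delta_\ell}}\,dF .$$
For $\ell\ge1$ the numerator is $(1-\ell)(1-(2-\ell)F)$. So $q<1$ for $\ell>1$, and $q'(1)=-2/3$.

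For $1/3\le\ell<1$, the inequality $\zeta\ge1-F$ shows that the numerator is at least $(1-\ell)(\zeta+\ell F-|\zeta'|F)$. This is nonnegative and not identically zero, so $q>1$.

For $\ell\le1/3$, we keep only the range $F\ge3/5$, where $\zeta$ is a constant in $[2/5,1/2]$. We get $q\ge\ell^{-1}\sqrt{\Delta_\ell(3/5)}\ge3\sqrt{0.44}>1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:1d}]
We may reduce $\delta_0$ without changing $\epsilon_0,c_0,C_0$.

\medskip\noindent\emph{Step 1 - Small maximum.}
Suppose $F_1:=\max F\le\delta_0$. Apply \eqref{out} on both sides of a maximum point, with $\ell=1+\epsilon_0/\gamma_1\le1+\ab/\alpha$. By Lemma \ref{l:EL}, $\int_{-\infty}^{x_1}\cL_1[f]\,dx\ge0$. So the left-hand side of \eqref{1d} is at least
$$\frac{\epsilon_0}{\gamma_1}(Q-2Q_1)-2\nu_1|x_1|-C .$$
By Lemma \ref{l:layer}, we have $Q-2Q_1\ge1$, $\gamma_1\le2\delta_0$ and $|x_{\delta_0}|\le C\log(1/\delta_0)$. By \eqref{nudx} and Lemma \ref{l:prof}(c), $\nu\,dx\le C(dG+d\log\gamma)$. Since $\nu$ is increasing,
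$$\nu_1|x_1|\le\int_{x_1}^{x_{\delta_0}}\nu\,dx+\nu(\delta_0)|x_{\delta_0}|\le C\log(1/\gamma_1).$$
Hence \eqref{1d} holds if $\delta_0$ is small. We now fix $\delta_0$.

\medskip\noindent\emph{Step 2 - Reduction to a bounded interval.}
Suppose $\max F\ge\delta_0$. Let $\ell_0>1$ be given by $M(\ell_0)=\delta_0$, and let $\delta\ll\min\{\delta_0,\epsilon_0/\ell_0\}$. Set $C_1:=8C_0$ and, for $0<\ell\le\ell_0$,
\begin{gather*}
B(\ell):=2\int_\delta^{M(\ell)}\sqrt{\Delta_\ell}\,\frac{dF}F,\\
\Xi(\ell):=B(\ell)-B(1)-B'(1)(\ell-1)-C_1\delta^2(\ell-1)^2 .
\end{gather*}
We have $B'(\ell)=-2\int_\delta^{M(\ell)}(\zeta+\ell F)\Delta_\ell^{-1/2}dF$, and therefore
$$\Xi'(\ell)=2(1-q(\ell))+O(\delta^2)(\ell-1).$$
By Lemma \ref{l:q}, we can fix $\delta$ so small that
\begin{equation}\label{Xi}
\Xi(\ell)\ge c(\ell-1)^2\qquad\text{for }0<\ell\le\ell_0 .
\end{equation}

Let $x_-$ and $x_+$ be the first and last points where $F=\delta$. Set $\xi_-:=x_--x_\delta$, $\xi_+:=x_++x_\delta$, $\nu_1:=\nu(\delta)$ and $Q_\delta:=\int_{x_\delta}^{-x_\delta}G|g_x|\,dx$. By Lemmas \ref{l:EL} and \ref{l:out}, for $0\le\ell\le\ell_0$ the left-hand side of \eqref{1d} is at least
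\begin{align*}
\cI_\ell:={}&\int_{x_-}^{x_+}(\cL_\ell[F]+\nu_1)\,dx-\int_{x_\delta}^{-x_\delta}(\cL_1[f]+\nu_1)\,dx\\
&+(\ell-1)Q_\delta-C_1\delta^2(\ell-1)^2+\frac{c_0}\Lambda\sum_\pm\min\{\xi_\pm^2,\Lambda^2\}.
\end{align*}
It remains to prove that $\cI:=\max_{0\le\ell\le\ell_0}\cI_\ell\ge0$ for all triples $(x_-,x_+,F)$ with $0\le F\in H^1(x_-,x_+)$, $F(x_\pm)=\delta$ and $\max F\ge\delta_0$.

We record the behavior as $\Lambda\to\infty$. By Lemma \ref{l:layer}, $\nu_1\to1/2$, $Q_\delta\to-B'(1)$, and the second integral in $\cI_\ell$ tends to $B(1)$. For $F\le\delta$, Lemma \ref{l:conv} gives $\cL_\ell+\nu_1\ge\nu_1/3\ge1/7$. The part of the tube with $F\ge\delta/2$ lies in a fixed compact set of the $(x,F)$-plane. Hence, for $F\ge\delta/2$,
\begin{equation}\label{pert}
\cL_\ell=\frac{\rho_0}{P^2}F_x^2-\frac{\rho_0}4\Big(F+\frac{\ell Z_0}{\rho_0}\Big)^2+\Lambda^{-2}\mathcal R .
\end{equation}
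Here $\mathcal R$ is a quadratic polynomial in $(F_x,\ell)$, whose coefficients are supported in that compact set and bounded in $C^3$.

\medskip\noindent\emph{Step 3 - Compactness.}
Take any sequence $\Lambda\to\infty$ and any triples with $\cI<0$. Since $P\le1$, \eqref{pert} gives $\cL_0+\nu_1\ge c(F_x/F)^2+c$ for $F\ge\delta/2$. So the inequality $\cI_0<0$ bounds the quantities
$$x_+-x_-,\qquad\int_{\{F\ge\delta/2\}}(F_x/F)^2\,dx,\qquad\xi_\pm^2/\Lambda .$$
Translate $x_-$ to the origin and pass to a subsequence. Then $x_+-x_-\to T$, and $\max\{F,\delta\}$ converges uniformly and weakly in $H^1$ to a function $\hat F$ on $[0,T]$. By lower semicontinuity, for every $\ell\in[0,\ell_0]$,
\begin{multline}\label{lsc}
\int_{\{\hat F>\delta\}}\Big(\frac{\zeta}{\hat F^2}\hat F_x^2+\frac{\Delta_\ell}{4\zeta}\Big)dx+\frac17\big|\{\hat F=\delta\}\big|\\
-B(1)-B'(1)(\ell-1)-C_1\delta^2(\ell-1)^2\le0 .
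\end{multline}

Choose $\ell$ with $M(\ell)=\max\hat F$. The integrand is then at least $\sqrt{\Delta_\ell}\,|\hat F_x|/\hat F$, so the integral is at least $B(\ell)$. By \eqref{Xi}, we must have $\ell=1$ and equality throughout. Thus $\hat F$ increases to $1/2$, then decreases, and solves \eqref{finf}. In other words, it is a translate of the part of $f_\infty$ above $\delta$, with possibly a flat piece inserted at the top.

The left-hand side of \eqref{lsc} attains its maximum at $\ell=1$, so its derivative in $\ell$ vanishes there. This derivative is zero for $f_\infty$, and a flat piece would make it negative. Hence there is no flat piece. It follows that $|\{F\le\delta\}|\to0$. By the bound on $F_x/F$, the function $F$ itself converges uniformly to $\hat F$.

\medskip\noindent\emph{Step 4 - Uniqueness of the minimizer.}
Suppose that $\inf\cI<0$ along a sequence $\Lambda\to\infty$. By Step 3, for large $\Lambda$ all triples with $\cI<0$ satisfy $F\ge3\delta/4$ and $|\xi_\pm|\le C\sqrt\Lambda$, and they are bounded in $H^1$. So $\cI$ has a minimizer, by the direct method. By Step 3 again, the constraint $\max F\ge\delta_0$ is not active.

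The function $\ell\mapsto\cI_\ell$ is a strictly concave quadratic polynomial, and $\partial_\ell\cL_\ell$ does not involve $F_x$. Hence its maximum point $\ell$ tends to $1$, and $\cI$ is differentiable at the minimizer. It follows that $F$ solves the Euler--Lagrange equation of $\cL_\ell$, and that
\begin{gather}
\cH_\ell(x_-)=\nu_1-\frac{2c_0}\Lambda\xi_-,\qquad \cH_\ell(x_+)=\nu_1+\frac{2c_0}\Lambda\xi_+,\label{e1}\\
\mathsf q+2C_1\delta^2(\ell-1)=Q_\delta,\qquad\text{where }\ \mathsf q:=-\int_{x_-}^{x_+}\partial_\ell\cL_\ell\,dx.\label{e2}
\end{gather}
By the equation, the convergence in Step 3 holds in $C^1$. So $F_x(x_-)>0$, the solution is determined by $(\xi_-,\cH_-,\ell)$ with $\cH_-:=\cH_\ell(x_-)$, and $x_+$ is its first return to the level $\delta$, which is transversal.

Consider $\mathsf T:=x_+-x_-$, $\mathsf q$ and
$$\mathsf d:=\cH_\ell(x_+)-\cH_\ell(x_-)=-\int_{x_-}^{x_+}\partial_x\cL_\ell\,dx$$
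as functions of $(\xi_-,\cH_-,\ell)$, for $|\xi_-|\le C\sqrt\Lambda$ and $(\cH_-,\ell)$ near $(1/2,1)$. In this range \eqref{pert} shows that $\partial_x\cL_\ell=O(\Lambda^{-3/2})$ in $C^2$, and that $\cL_\ell+\frac12$ converges in $C^3$ to \eqref{Linf}. Therefore $\mathsf T$ and $\mathsf q$ are bounded in $C^1$, and
$$|\partial_{\xi_-}\mathsf T|+|\partial_{\xi_-}\mathsf q|+|\nabla\mathsf d|\le C\Lambda^{-3/2}.$$
At $(\cH_-,\ell)=(1/2,1)$ we have $\partial_\ell\mathsf q+2C_1\delta^2\to-\Xi''(1)<0$. So this derivative stays away from zero in a fixed neighborhood.

By Lemma \ref{l:EL}, the function $f$ solves \eqref{e1}--\eqref{e2} with $(\xi_-,\cH_-,\ell)=(0,\nu_1,1)$ and $\xi_+=\mathsf d=0$. We compare the two solutions. The first equation in \eqref{e1}, then \eqref{e2}, and then the bounds on $\mathsf T$ give
$$|\cH_--\nu_1|+|\ell-1|+|\xi_+-\xi_-|\le C\Lambda^{-1}|\xi_-| .$$
Subtracting the two equations in \eqref{e1}, we get
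$$2c_0\Lambda^{-1}|\xi_++\xi_-|=|\mathsf d|\le C\Lambda^{-3/2}|\xi_-| .$$
For large $\Lambda$ these inequalities force $\xi_-=0$. So the minimizer is $f$, for which $\cI\ge\cI_1=0$, a contradiction. The proposition follows with $\ell_*:=\max\{\ell_0,1+\ab/\alpha\}$.
\end{proof}

\section{The general case}\label{s:gen}
We fix $\Lambda$ so large that Proposition \ref{p:1d} holds. In the next two proofs, constants may depend on $n$ and $\Lambda$.

\begin{proof}[Proof of Theorem \ref{t:mono}]
Let $Z$ and $Q$ be as in Section \ref{s:1d}. If $F(t,\cdot)\not\equiv0$, the function $\Phi\mapsto\Phi^{-1}\int Z(F/\Phi,V)\,ds$ decreases strictly from $\infty$ to $0$. So \eqref{Phi} defines $\Phi$. Define $\Phi^\epsilon(t)$ in the same way from $F^\epsilon$ and $V^\epsilon$. By Lemma \ref{l:level}, once $\Phi^\epsilon$ is positive it remains positive, and it is then of class $C^1$.

Fix such a $t$, drop the index $\epsilon$, and divide $s$ and $F$ by $\Phi(t)$, so that $\Phi(t)=1$ and $\int Z\,ds=Q$. Differentiating \eqref{Phi} and recalling that $Z_V=2bZ_F$, we get
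$$\Phi_t\int_{I_t}(Z+FZ_F)\,ds=\int_{I_t}Z_F\,(F_t+2bV_t)\,ds .$$
Apply \eqref{level} with the values of $b$ and $\tau$ given by \eqref{Z}. Change variables from $s$ to $\theta$, and set $p:=(\Pi/P)|ds/d\theta|$. For every $\ell\in[0,\ell_*]$ we obtain
\begin{multline*}
(\Phi_t-\alpha)\int_{I_t}(Z+FZ_F)\,ds\ge\int_0^\pi\cK_\ell(\theta,F,F',p)\,d\theta+\alpha(\ell-1)Q\\
-\int_{I_t}(\ab FZ_F+\alpha\ell Z)\Big(1-\frac\Pi P\Big)ds .
\end{multline*}
By Proposition \ref{p:1d}, the sum of the first two terms on the right is nonnegative for some $\ell$. The functions $Z$ and $FZ_F$ are bounded, and the integral on the left is at least $Q$. Undoing the normalization, we arrive at
$$\Phi^\epsilon_t\ge\alpha\Phi^\epsilon-C\int_{I_t^\epsilon}\Big(1-\frac{\Pi^\epsilon}{P(V^\epsilon)}\Big)ds .$$

The integrand lies in $[0,1]$. It tends to $0$ for almost every $(t,s)$ with $s$ strictly between the minimum and the maximum of $u$ on $\partial B_r$. By the continuity of $u$, a value $s$ outside this closed range does not belong to $I^\epsilon_t$ for small $\epsilon$. So the error tends to $0$ in $L^1_{\rm loc}(dt)$. Since $F^\epsilon\to F$ and $V^\epsilon\to V$ almost everywhere and $Z$ is bounded, $\Phi^\epsilon\to\Phi$ for almost every $t$. Integrating the differential inequality and letting $\epsilon\to0$ concludes the proof.
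\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume $R=1$ and $O(1)=1$, where $O(r):=\osc_{B_r}u$. Since $Z$ is bounded and $F=0$ when $s$ is outside the range of $u$ on $\partial B_r$, we have $\Phi(r)\le CO(r)$. By Theorem \ref{t:mono}, $\Phi(r)\le Cr^\alpha$ for almost every $r$.

Let $r\le1/4$. Since $r^mF$ is non-decreasing in $r$, averaging over the radii in $(r,3r/2)$ and using Caccioppoli's inequality gives $F(t,s)\le CO(2r)$. Integrating \eqref{flux} in $s$, we also have
$$\int_\R F(t,s)\,ds=\frac{r^{2-n}}{|\Sp^{n-2}|}\int_{B_r}A\nabla u\cdot\nabla u\,dx\ge c\,O(r/2)^2,$$
by Poincar\'e's inequality and the local boundedness estimate \cite[Theorem 8.17]{GT}. As $Z(F,V)\ge c\min\{F,1\}$, \eqref{Phi} yields $\int F\,ds\le C\Phi(r)O(2r)$. Hence
$$O(r/2)^2\le Cr^\alpha O(2r)$$
for almost every $r\le1/4$, and for every such $r$ by continuity. The numbers $a_i:=4^{i\alpha}O(4^{-i})$ thus satisfy $a_{i+1}^2\le Ca_i$ for $i\ge1$, and so they are bounded. This proves \eqref{osc}.

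Applying \eqref{osc} around every point gives $u\in C^{0,\alpha}_{\rm loc}$, and letting $R\to\infty$ gives the Liouville property. So $\alpha^*\ge\alpha$ and $k^*\ge\alpha$. Proposition \ref{p:ex} gives the opposite inequalities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:asy}]
Fix a large $T$, and set $\theta_1:=T/\Lambda$ and $\theta_2:=\pi/2-T/\Lambda$. On $(\theta_1,\theta_2)$ we have $w'\ge c\Lambda w$, as in the proof of Lemma \ref{l:prof}. By \eqref{ric},
$$(\log Pw)'=\Lm\ab+O\big(\Lambda(\alpha/w+w)\big).$$
Since $\alpha/w(\theta_1)\le C/T$, and $w(\theta_2)\le C/T$ by the proof of Lemma \ref{l:layer}, integration gives
$$\log\frac{P(\theta_2)w(\theta_2)}{P(\theta_1)w(\theta_1)}=\Lm\ab\,(\theta_2-\theta_1)+O(1/T).$$
Let $\Lambda\to\infty$. Then $\Lm\ab-m\Lambda/2\to0$, $\Lambda^mP(\theta_1)\to T^m$ and $P(\theta_2)\to1$. The number $w(\theta_2)$ has a positive limit, by Lemma \ref{l:layer}. So does $w(\theta_1)/\alpha$, because \eqref{ric}, written for $w/\alpha$ in the variable $\Lambda\theta$, converges to
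$$Y'+\frac m{\vartheta}\,Y=\frac m2\big(1+\sqrt{1+Y^2}\big),\qquad Y(0)=0,$$
where $\vartheta=\Lambda\theta$. Therefore the upper and lower limits of $\log(\alpha\Lambda^{-m}e^{m\pi\Lambda/4})$ are finite and differ by $O(1/T)$. Since $T$ is arbitrary, the claim follows from Theorem \ref{t:main}.
\end{proof}

\end{document}
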